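# Periodic waves of the fractional Laplacian: uniqueness for the fractional KdV equation, and chaos for a cubic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1/2\le s<1$ we prove that $(-\Delta)^su+\omega u=u^2$ has exactly one single-lobe $2\pi$-periodic solution when $\omega>1$, and no nonconstant $2\pi$-periodic solution when $0\le\omega\le1$. The wave is nondegenerate on every multiple of its period, and this determines the global bifurcation branches completely. We then show that such ODE-like behaviour fails in general. For every $s\in(0,1)$ there is a polynomial $f$, cubic if $s\ge1/2$, for which $(-\Delta)^su=f(u)$ has asymmetric periodic solutions and spatially chaotic bounded solutions. This disproves a conjecture going back to Solà-Morales and answers a question of Cabré, Csató and Mas.

## 1. Introduction

Throughout, $A=(-\Delta)^s$ in one dimension, $\alpha=2s$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. The phase plane describes all bounded solutions of $-u''=f(u)$. We ask how much of that description survives for $Au=f(u)$.

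### 1.1 The fractional KdV equation

Sampedro [Sa] studied periodic traveling waves of the fractional KdV equation through

$$Au=\lambda u+u^2\quad\text{on }\mathbb T,\qquad \tfrac12\le s<1. \tag{1}$$

Solutions are taken in $H^\alpha(\mathbb T)$ and are smooth by bootstrapping. The symmetry $(\lambda,u)\mapsto(-\lambda,u+\lambda)$ reduces (1) to

$$Au+\omega u=u^2\quad\text{on }\mathbb T,\qquad \omega=|\lambda|. \tag{2}$$

Call a solution *single-lobe* if it is even, nonconstant and nonincreasing on $[0,\pi]$. Let $\mathfrak S\subset\mathbb R\times H^\alpha$ consist of the even solutions $(\lambda,u)$ of (1) with $u\ne0$, together with the points $(k^\alpha,0)$, $k\ge0$. Let $\mathscr C_k$ be the connected component of $\mathfrak S$ containing $(k^\alpha,0)$.

The best previous results I know are these.

* For $s=1/2$, Amick and Toland [AT] found all solutions explicitly.
* Sampedro [Sa] proved that $\mathscr C_1$ is unbounded and that nonconstant solutions exist for $|\lambda|>1$. For $s>1/2$, his results do not exclude folds, secondary bifurcations, or coincidences among the $\mathscr C_k$.
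* Nondegeneracy was studied for constrained minimizers in [HJ, HS, NLP]. Natali, Le and Pelinovsky [NLP] conjectured it, on zero-mean functions, for their family of waves.
* On the line, uniqueness of solitary waves is due to Frank and Lenzmann [FL] for ground states, and to Fall and Weth [FW] for all positive solutions. See [JZZ] for other nonlinearities. Fall and Weth state that they expect uniqueness of single-lobe periodic solutions. To my knowledge this was open for $s\ne1/2$, even for ground states.

**Theorem A.** *Let $1/2\le s<1$.*

*(a) For $0\le\omega\le1$, every solution of (2) is constant.*

*(b) For $\omega>1$, equation (2) has exactly one single-lobe solution $Q_\omega$. Its Fourier coefficients form a positive log-concave sequence.*

*(c) For every $k\ge1$, the operator $L=A+\omega-2Q_\omega$ on $L^2(\mathbb R/2\pi k\mathbb Z)$ has kernel $\mathbb RQ_\omega'$ and exactly $2k-1$ negative eigenvalues.*

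*(d) For $k\ge1$, the component $\mathscr C_k$ consists exactly of $(k^\alpha,0)$ and the two real-analytic graphs*

$$u^+_{k,\lambda}(x)=k^\alpha Q_{\lambda/k^\alpha}(kx)-\lambda,\qquad u^-_{k,\lambda}(x)=u^+_{k,\lambda}(x+\pi/k),\qquad \lambda>k^\alpha .$$

*In particular, the $\mathscr C_k$ are pairwise disjoint and have no folds or secondary bifurcations.*

No minimality or Morse index assumption is made. Nonconstant constrained minimizers are single-lobe up to translation [CCM, Theorem 1.1], so (b) includes uniqueness of periodic ground states. By [NLP, Remark 1.4], part (c) proves the conjecture of that paper for $1\le\alpha<2$. Some lower bound on $s$ is necessary: for $\alpha<\log_23-1$ the bifurcation is subcritical [LP], and (a) fails.

### 1.2 General nonlinearities

A bounded solution of $-u''=f(u)$ is monotone, or even about a point and monotone on each side of it, or periodic. Cabré, Csató and Mas [CCM, §1.1] record the conjecture that the same trichotomy holds for $Au=f(u)$, a question they learned from Solà-Morales. They note that it is known only for the Benjamin–Ono and Peierls–Nabarro equations. They also ask whether every periodic solution is even up to translation [CCM, Open problem 1.2]; see also [Ca, §5]. Both questions have negative answers.

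**Theorem B.** *For every $s\in(0,1)$ there are a polynomial $f$ and a uniformly bounded family of smooth solutions $u_e$ of $Au=f(u)$ on $\mathbb R$, indexed by $e\in\{0,1\}^{\mathbb Z}$, with the following properties.*

*(i) $u_e$ has no limit at $\pm\infty$, and it is periodic if and only if $e$ is.*

*(ii) If $u_{e'}(x)\equiv u_e(b\pm x)$, then $e'_k\equiv e_{l\pm k}$ for some integer $l$, with the same sign.*

*If $s\ge1/2$, one may take $f(u)=-u-u^2+\tau u^3$ for any sufficiently small $\tau>0$.*

Every nonperiodic $e$ violates the trichotomy. The periodic word $001011$ is not a shift of its reversal, so it gives a periodic solution that is not even about any point. An affine change of $u$ turns the cubic equation into $A\psi+c\psi+b=\psi^3$, the traveling-wave equation of the fractional modified KdV equation.

### 1.3 Methods

Albert [Al] and Angulo and Natali [AN] showed that a log-concave Fourier transform gives spectral information, and verified this for explicit waves. The main step here is to prove log-concavity without a formula (§4). The monotone coupling behind Efron's theorem [Ef] then yields uniqueness as well as nondegeneracy (§5). Section 3 uses the classical dimension walk for Gegenbauer polynomials; a related induction for a local equation appears in [Cl].

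Theorem B uses a Lyapunov–Schmidt reduction of the type in [DPW], together with a flux analogous to the Hamiltonian of [CS].

In §§2–6 we assume $1\le\alpha<2$ and write $m_n=|n|^\alpha+\omega$. In terms of the Fourier coefficients $c_n$ of $u$, equation (2) reads

$$m_nc_n=(c*c)_n,\qquad n\in\mathbb Z. \tag{3}$$

## 2. Proof of Theorem A(a)

Let $u$ be a nonconstant solution. Put

$$\theta=2c_0-\omega,\qquad E=\sum_{n\ge1}|c_n|^2>0,\qquad D=\sum_{j,k\ge1}|c_{j+k}|^2=\sum_{n\ge1}(n-1)|c_n|^2 .$$

Equation (3) at $n=0$ gives $\omega^2=\theta^2+8E$. Multiply (2) by $u-c_0$ and integrate. Using $n^\alpha\ge n$ and Cauchy–Schwarz,

$$D+(1-\theta)E\le\sum_{n\ge1}(n^\alpha-\theta)|c_n|^2=3\operatorname{Re}\sum_{j,k\ge1}c_jc_k\overline{c_{j+k}}\le3E\sqrt D\le D+\tfrac94E^2 .$$

Thus $1-\theta\le\frac94E$, and $\omega^2\ge1-2(1-\theta)+8E\ge1+\frac72E>1$. ∎

## 3. Single-lobe solutions have positive Fourier coefficients

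For a self-adjoint operator $H\ge0$ we have, in the sense of forms,

$$\langle H^sv,v\rangle=\frac{\sin\pi s}{\pi}\int_0^\infty t^{s-1}\big\langle v-t(H+t)^{-1}v,\,v\big\rangle\,dt. \tag{4}$$

This gives the Löwner–Heinz inequality: $H\le\tilde H$ implies $H^s\le\tilde H^s$.

**Lemma 1.** *The Fourier coefficients of a single-lobe solution of (2) satisfy $c_0\ge c_1\ge c_2\ge\dots>0$.*

*Proof.* By (a), $\omega>1$. Also $u=(A+\omega)^{-1}u^2>0$. Write $u(x)=U(\cos x)$, where $U=c_0+2\sum_{n\ge1}c_nT_n$ and the $T_n$ are the Chebyshev polynomials. Since $|T_n^{(k)}|\le n^{2k}$ on $[-1,1]$, we have $U\in C^\infty[-1,1]$. For $k\ge1$ set

$$u_k(x)=\sin^kx\;U^{(k)}(\cos x),\qquad H_k=-\partial_x^2+\frac{k(k-1)}{\sin^2x}\quad\text{on }(0,\pi).$$

Here $H_k$ is defined by its form on $H^1_0(0,\pi)$, which is closed by Hardy's inequality. By Gegenbauer's equation, $\sin^kx\,T_n^{(k)}(\cos x)$ is an eigenfunction of $H_k$ with eigenvalue $n^2$ for each $n\ge k$. Differentiating (2) $k$ times in the variable $\cos x$ therefore gives

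$$L_ku_k=\sum_{j=1}^{k-1}\binom kj u_ju_{k-j},\qquad L_k:=H_k^s+\omega-2u. \tag{5}$$

The semigroup of $H_k$ preserves positivity, and by subordination so does that of $H_k^s$. By the Beurling–Deny criterion, the form domain of $L_k$ is stable under $v\mapsto v^\pm$, and $\langle L_kv^+,v^-\rangle\le0$.

We have $u_1=-u'\ge0$ and $u_1=(H_1^s+\omega)^{-1}(2uu_1)$. This resolvent is a positive mixture of Dirichlet heat kernels, so $u_1>0$ on $(0,\pi)$. The lowest eigenvalue of $L_1$ has a nonnegative eigenfunction, which cannot be orthogonal to $u_1$. Hence $L_1\ge0$.

For $k\ge2$ we have $H_k\ge H_1+2$. Thus, for every $v\neq0$ in the form domain,

$$\langle L_kv,v\rangle\ge\big\langle((H_1+2)^s-H_1^s)v,v\big\rangle>0 .$$

Suppose $u_1,\dots,u_{k-1}\ge0$. Testing (5) with $u_k^-$ gives $0\le\langle L_ku_k,u_k^-\rangle\le-\langle L_ku_k^-,u_k^-\rangle$, so $u_k\ge0$. By induction, all derivatives of $U$ are nonnegative.

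Bernstein's theorem on absolutely monotone functions now gives $U(t)=\sum_k a_k(1+t)^k$ on $[-1,1]$, with $a_k\ge0$. Since

$$(1+\cos x)^k=2^{-k}\sum_{|n|\le k}\binom{2k}{k+n}e^{inx},$$

the $c_n$ are nonnegative and nonincreasing for $n\ge0$. Finally, $c_1>0$ because $u$ is nonconstant, and (3) gives $m_nc_n\ge c_1c_{n-1}$. ∎

## 4. A log-concave solution

**Proposition 2.** *For $\omega>1$, equation (3) has an even, positive, exponentially decaying solution for which $r_n=c_{n+1}/c_n$ is nonincreasing on $\mathbb Z$ and $r_0<1$.*

*Proof.* **The fixed-point problem.** Choose $0<\varepsilon<\omega/(\omega+1)$ so small that $2\frac{1-\varepsilon^2}{1+\varepsilon^2}\ge1+\frac1\omega$. Define the decreasing sequence

$$B_1=3,\qquad B_n=\frac{1+\alpha/(n-1)}{1+\alpha/n}=1+\frac{\alpha}{(n-1)(n+\alpha)}\quad(n\ge2).$$

Let $I_0=[1+1/\omega,\,1/\varepsilon]$ and $I_n=[1,B_n]$ for $n\ge1$. To each $q\in\prod_{n\ge0}I_n$ associate the even positive sequence $c$ determined by

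$$r_0=1/q_0,\qquad r_n=r_{n-1}/q_n\ \ (n\ge1),\qquad (c*c)_0=\omega c_0 .$$

Its ratios $r_n$ are nonincreasing on $\mathbb Z$, and $c_n\le\omega\,(\omega/(\omega+1))^{|n|}$. Consequently $M_n:=(c*c)_n/c_n$ is continuous in $q$ for the product topology. We have $M_0=m_0$, and we want $M_n=m_n$ for all $n$.

Consider the map that replaces each $q_n$ by the point of $I_n$ nearest to $q_n-(M_{n+1}-m_{n+1})$. It has a fixed point by the Schauder–Tychonoff theorem. At that point, $M_{n+1}>m_{n+1}$ is possible only if $q_n=\min I_n$, and $M_{n+1}<m_{n+1}$ only if $q_n=\max I_n$. By induction, it suffices to prove the following.

**Claim.** *Suppose $M_j=m_j$ for $0\le j\le n$. If $q_n=\min I_n$, then $M_{n+1}\le m_{n+1}$. If $q_n=\max I_n$, then $M_{n+1}\ge m_{n+1}$.*

**The case $n=0$.** With $d=c*c$ we have $M_1/M_0=q_0d_1/d_0$. Cauchy–Schwarz gives $d_1\le d_0$, which settles the left endpoint. At the right endpoint, use $d_1\ge2c_0c_1$ and $d_0\le c_0^2\frac{1+\varepsilon^2}{1-\varepsilon^2}$.

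**Preparation for $n\ge1$.** Put $N=n-1$, $\gamma=\alpha-1\in[0,1)$ and $\Delta^2y_n=y_{n+1}-2y_n+y_{n-1}$. It suffices to compare $\Delta^2M_n$ with $\Delta^2m_n$. In the expansion

$$n^{2-\alpha}\Delta^2m_n=2\sum_{k\ge1}\binom{\alpha}{2k}n^{2-2k}$$

all terms are nonnegative. The value at $n=1$ is $2^\alpha-2\le\alpha$. Hence

$$\alpha\gamma\,n^{\alpha-2}\le\Delta^2m_n\le\alpha\,n^{\alpha-2}. \tag{6}$$

For $i\ge0$ split $M_i=\mu_i+\nu_i$, where

$$\mu_i=\frac1{c_i}\sum_{j=1}^ic_jc_{i-j},\qquad \nu_i=c_0+2\sum_{k\ge1}c_k\frac{c_{i+k}}{c_i}.$$

Then $\mu_0=0$ and $\mu_1=c_0$. By log-concavity, $\nu_i$ is nonincreasing. So

$$\mu_i-i^\alpha=\omega-\nu_i\ \text{ is nonnegative and nondecreasing for }0\le i\le n. \tag{7}$$

For $j\in\mathbb Z$ let $w_j=c_jc_{N-j}/c_N$ and $x_j=r_j/r_N-1$. Then $w_j=w_{N-j}$, the sequence $x_j$ is nonincreasing, and $x_N=0$. Moreover,

$$w_j(1+x_j)=\frac{c_{j+1}c_{N-j}}{c_n},\qquad q_nw_j(1+x_j)(1+x_{N-j})=\frac{c_{j+1}c_{n-j}}{c_{n+1}}. \tag{8}$$

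**The right endpoint $q_n=B_n$.** For $k\ge1$, the sequence $y_i=c_{i+k}/c_i$ satisfies $y_{n+1}y_{n-1}/y_n^2=q_n/q_{n+k}\ge1$. Hence $\Delta^2y_n\ge0$, and so $\Delta^2\nu_n\ge0$.

Sum (8) over $0\le j\le N$, a range in which $x_jx_{N-j}\ge0$. Since $\sum_{j=0}^Nw_j=\mu_N+c_0$, this gives

$$\mu_{n+1}-c_0\ge B_n(2\mu_n-\mu_N-c_0).$$

Using $c_0=\mu_1$ and (7), we obtain

$$\Delta^2M_n\ge\Delta^2\mu_n\ge(B_n-1)(2n^\alpha-N^\alpha-1).$$

For $n=1$ the right side is $2\ge\alpha$. For $n\ge2$, the bounds $N^\gamma\le n^{\gamma-1}(n-\gamma)$ and $1\le n^\gamma$ give

$$2n^\alpha-N^\alpha-1\ge n^{\alpha-2}(n^2+\gamma n-\gamma)\ge n^{\alpha-2}(n-1)(n+\alpha).$$

In both cases $\Delta^2M_n\ge\alpha n^{\alpha-2}\ge\Delta^2m_n$, by (6).

**The left endpoint $q_n=1$.** Summing (8) over $\mathbb Z$ gives

$$\Delta^2M_n=\sum_{j\in\mathbb Z}w_jx_jx_{N-j}. \tag{9}$$

Let $\kappa=\min(x_0,\alpha/n)\ge0$. For $j>N$ we have $x_j\le0$ and $x_{N-j}\ge\kappa$. By symmetry, the terms of (9) with $j\notin[0,N]$ sum to at most

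$$2\kappa\sum_{j>N}w_jx_j=\kappa(\nu_n-\nu_N). \tag{10}$$

For the remaining terms put $a_j=(2j+1)/(2n)$. We show that

$$x_jx_k\le\kappa(a_jx_j+a_kx_k)\qquad\text{whenever }j,k\ge0,\ j+k=N. \tag{11}$$

Here $a_j+a_k=1$ and $0\le x_j,x_k\le x_0$, so (11) is clear if $\kappa=x_0$. It is also clear if $jk=0$, since $x_N=0$. Otherwise the product of the $B_i$ telescopes:

$$x_j\le\prod_{i=j+1}^NB_i-1=\frac{\alpha k}{j(N+\alpha)}\le\frac\alpha n\cdot\frac kj,\qquad\text{and likewise}\qquad x_k\le\frac\alpha n\cdot\frac jk .$$

Also $a_j\frac kj+a_k\frac jk=\frac1{2n}\big(2N+\frac kj+\frac jk\big)\ge1$. Multiplying this by $x_jx_k$ and using the two bounds proves (11) with $\kappa=\alpha/n$.

The symmetry of convolution sums gives

$$\sum_{j=0}^N(2j+1)w_j=n(\mu_N+c_0),\qquad\sum_{j=0}^N(2j+1)w_j(1+x_j)=N\mu_n+nc_0 .$$

By (11), the terms of (9) with $0\le j\le N$ therefore sum to at most $\kappa(\mu_n-\mu_N-\mu_n/n)$. Add (10), and use (7) and then (6):

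$$\Delta^2M_n\le\kappa\Big(m_n-m_N-\frac{\mu_n}n\Big)\le\kappa\,(Nn^\gamma-N^\alpha)\le\frac\alpha n\,\gamma n^\gamma\le\Delta^2m_n .$$

The third inequality uses concavity of $t^\gamma$. This proves the claim and the proposition. ∎

## 5. Uniqueness and nondegeneracy

Fix the sequence $c$ of Proposition 2. For $n\in\mathbb Z$ define

$$p_n(j)=\frac{c_jc_{n-j}}{m_nc_n},\qquad b_n(j)=\sum_{i\le j}\big(p_n(i)-p_{n+1}(i)\big).$$

By (3), each $p_n$ is a probability distribution on $\mathbb Z$.

**Lemma 3.** *We have $b_n(j)>0$ and*

$$p_n(j)=b_n(j)+b_n(n-j),\qquad p_{n+1}(j)=b_n(j-1)+b_n(n-j). \tag{12}$$

*Proof.* The ratio $p_{n+1}(i)/p_n(i)$ is proportional to $r_{n-i}$, so it is nondecreasing and nonconstant in $i$. Thus $p_n-p_{n+1}$ is positive near $-\infty$, is negative near $+\infty$, changes sign once, and has sum zero. Its partial sums are therefore positive.

The symmetry $p_n(i)=p_n(n-i)$ gives

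$$b_n(n-j)=\sum_{i\ge j}p_n(i)-\sum_{i\ge j+1}p_{n+1}(i).$$

Adding $b_n(j)$ or $b_n(j-1)$ yields (12). ∎

**Lemma 4.** *Let $\tilde c$ be an even, positive, rapidly decaying solution of (3) that is nonincreasing in $|n|$. Define $\tilde p_n$ from $\tilde c$ as above. Let $P$ be a stochastic matrix with $0<P(n,j)\le2\tilde p_n(j)$. Then every sequence $R$ that is bounded below and satisfies $PR=R$ is constant.*

*Proof.* If $|j|=|n|+k$ with $k\ge0$, then $\tilde p_n(j)\le\tilde c_k/m_n$. Hence, for some $n_0$ and all $|n|>n_0$,

$$\sum_jP(n,j)\,(|j|-|n|+1)\le\frac4{m_n}\sum_{k\ge0}(k+1)\tilde c_k<1 .$$

That is, $\sum_jP(n,j)|j|<|n|$ for $|n|>n_0$.

For $\delta>0$, let $n$ minimize $R_n+\delta|n|$. Since $PR=R$, we get $\sum_jP(n,j)|j|\ge|n|$, so $|n|\le n_0$. Letting $\delta\to0$ shows that $R$ attains its infimum. As all entries of $P$ are positive, $R$ is constant. ∎

### Proof of Theorem A(b)

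Existence is standard. Minimize $\langle(A+\omega)v,v\rangle$ subject to $\int|v|^3=1$. Periodic symmetric decreasing rearrangement does not increase $\langle Av,v\rangle$ [CCM], so there is a nonnegative even minimizer that is nonincreasing on $[0,\pi]$. A multiple of it solves (2). It is nonconstant, because the second variation at a constant in the direction $\cos x$ has the sign of $1-\omega<0$.

Now let $\tilde c$ be the coefficient sequence of any single-lobe solution. By Lemma 1, it satisfies the hypotheses of Lemma 4. Put $f_n=\tilde c_n/c_n$. Equation (3) gives $f_n=\sum_jp_n(j)f_jf_{n-j}$. By (12),

$$f_n=2\sum_jb_n(j)f_jf_{n-j},\qquad f_{n+1}=2\sum_jb_n(j)f_{j+1}f_{n-j}.$$

The first identity says that $P(n,j)=2b_n(j)f_jf_{n-j}/f_n$ is stochastic. The second says that $R_n=f_{n+1}/f_n>0$ satisfies $PR=R$. Since $0<b_n(j)\le p_n(j)$, we have $0<P(n,j)\le2\tilde p_n(j)$.

By Lemma 4, $R$ is constant. Evenness gives $R_{-1}R_0=1$, so $f$ is constant. Then $f=f^2$, so $\tilde c=c$. ∎

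### Proof of Theorem A(c) for $k=1$

Write $Q=Q_\omega$. Give $H^s(\mathbb T;\mathbb C)$ the inner product $\langle(A+\omega)v,w\rangle$. The operator $S=2(A+\omega)^{-1}Q$ is compact, self-adjoint and nonnegative on this space, and $L=(A+\omega)(I-S)$.

Write $\hat v(n)=c_n\phi_n$. The space becomes $\ell^2(\mathbb Z,m_nc_n^2)$, and

$$(S\phi)_n=2\sum_jp_n(j)\phi_j .$$

This matrix is real, so we may work with real sequences. Constants have eigenvalue $2$. The sequence $\phi_n=n$, which corresponds to $Q'$, has eigenvalue $1$.

For Lipschitz $\phi$, (12) gives

$$(S\phi)_{n+1}-(S\phi)_n=\sum_j2b_n(j)(\phi_{j+1}-\phi_j),\qquad\sum_j2b_n(j)=1. \tag{13}$$

So $S$ does not increase Lipschitz constants. On $\{1\}^\perp$ the norm is bounded by a multiple of the Lipschitz constant, because $\sum n^2m_nc_n^2<\infty$. Thus $S^i\phi$ stays bounded as $i\to\infty$ for a dense set of $\phi\in\{1\}^\perp$. It follows that $0\le S\le1$ on $\{1\}^\perp$. Hence $L$ has exactly one negative eigenvalue.

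For Lipschitz $\phi\perp1$, the iterates $S^i\phi$ converge to the projection of $\phi$ onto $\ker(I-S)$. That projection is therefore Lipschitz. The kernel is finite-dimensional, so by density all its elements are Lipschitz. By (13) and Lemma 4 with $P=2b$, they have constant increments. As $S1=2$, they are multiples of $\phi_n=n$. Thus $\ker L=\mathbb RQ'$. ∎

## 6. Multiple periods and the global branches

### Proof of Theorem A(c) for all $k$

Let $H=-\partial_x^2$ on $\mathbb R/2\pi k\mathbb Z$. Let $H_N$ and $H_D$ be the direct sums of the Neumann and Dirichlet Laplacians on the $2k$ intervals $J_j=(j\pi,(j+1)\pi)$. Then $H_N\le H\le H_D$, and the same holds for their $s$-th powers.

On each $J_j$, the operator $H_N^s+\omega-2Q$ is unitarily equivalent to $L$ acting on even $2\pi$-periodic functions. By §5 it has at most one nonpositive eigenvalue. Hence $L$ has at most $2k$ nonpositive eigenvalues.

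Every $z=\sum_j\zeta_jQ'\mathbf 1_{J_j}$ lies in the kernel of $H_D^s+\omega-2Q$. By (4),

$$\langle Lz,z\rangle=-\frac{\sin\pi s}\pi\int_0^\infty t^s\big\langle[(H+t)^{-1}-(H_D+t)^{-1}]z,\,z\big\rangle\,dt\le0 .$$

The operator in brackets is nonnegative, so equality forces

$$(H+1)^{-1}z=(H_D+1)^{-1}z=\sum_j\zeta_j\,y\,\mathbf 1_{J_j},\qquad y=(H+1)^{-1}Q'.$$

The function $y$ vanishes on $\pi\mathbb Z$, and $y'\ne0$ there by Hopf's lemma. The left side is $C^1$, so all the $\zeta_j$ are equal.

Thus $L$ is negative definite on a space of dimension $2k-1$. Together with $LQ'=0$, this accounts for all $2k$ nonpositive eigenvalues. ∎

### Proof of Theorem A(d)

From $\omega c_0=\sum c_j^2$ we get $\sum c_j^2\le\omega^2$, and then $c_n\le\omega^2/m_n$ by (3). By Hausdorff–Young, $Q_\omega$ is bounded in $L^4$ for bounded $\omega$. By (2), it is then bounded in $H^\alpha$ and in $H^{2\alpha}$. So the family is precompact in $H^\alpha$.

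At a maximum point $AQ_\omega\ge0$, so $\max Q_\omega\ge\omega$. Also $m_1c_1\ge2c_0c_1$, so the mean of $Q_\omega$ is at most $(\omega+1)/2$.

If $\omega_j\to\omega>1$, every limit point of $Q_{\omega_j}$ is therefore nonconstant, and equals $Q_\omega$ by (b). If $\omega_j\downarrow1$, every limit point equals $1$ by (a). Thus $\omega\mapsto Q_\omega$ is continuous on $[1,\infty)$, with $Q_1=1$.

By scaling, the set $\Gamma_k$ described in (d) lies in $\mathfrak S$. We have just shown that it is closed and connected. By (c), the linearization at $u^\pm_{k,\lambda}$ is invertible on even functions. The analytic implicit function theorem shows that both graphs are analytic and open in $\mathfrak S$.

Near $(k^\alpha,0)$, the Crandall–Rabinowitz theorem shows that $\mathfrak S$ is a single arc, parametrized by the coefficient of $\cos kx$ [Sa, Theorem 4.1]. This coefficient is positive on one graph and negative on the other, and it tends to zero as $\lambda\downarrow k^\alpha$. So $\Gamma_k$ contains a neighbourhood of $(k^\alpha,0)$ in $\mathfrak S$. Being open, closed and connected, $\Gamma_k$ equals $\mathscr C_k$. ∎

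## 7. Gluing heavy and light pulses

From now on $0<s<1$ and $\beta=2+\alpha$. The notation is independent of §§2–6.

Distant pulses interact through a force of order (distance)$^{-\beta}$. Because this is a power law, a sufficiently light pulse between two heavy ones barely disturbs their interaction, however far apart they are. Each gap in a chain of heavy pulses can therefore be filled or left empty at will.

### Preliminaries

Rotating the contour in the Fourier integral shows that the kernel of $(A+1)^{-1}$ on $\mathbb R$ is

$$G(x)=\frac{\sin\pi s}\pi\int_0^\infty\frac{t^\alpha e^{-t|x|}}{1+2t^\alpha\cos\pi s+t^{2\alpha}}\,dt. \tag{14}$$

Thus $G$ is positive and strictly decreasing in $|x|$, with $\int G=1$ and $\int|xG'|<\infty$. Moreover,

$$G\le C|x|^{-1-\alpha},\qquad|G'|\le C|x|^{-\beta},\qquad|x|^\beta|G'(x)|\to\kappa>0\quad(|x|\to\infty).$$

Call $g\in C^1(\mathbb R)$ *admissible* if $g(0)=g'(0)=0$. We write $Au+u=g(u)$ as $u=G*g(u)$. By the usual Hölder bootstrap, bounded solutions have a bounded continuous derivative, and they are smooth if $g$ is.

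We use the following decay principle. Suppose $w$ is bounded and $|w|\le G*(\frac12|w|+C\mathbf 1_E)$, where $E=\bigcup_i[x_i-R,x_i+R]$. Iteration gives $|w|\le C(A+\frac12)^{-1}\mathbf 1_E$. The kernel of this resolvent is a rescaling of $G$, so

$$|w(x)|\le C'\sum_i(1+|x-x_i|)^{-1-\alpha}. \tag{15}$$

A *pulse* is a nonzero even solution $V$ that tends to zero at infinity. Its *mass* is $\int V=\int g(V)$. It is *nondegenerate* if every bounded solution of $w=G*(g'(V)w)$ is a multiple of $V'$. By (15), $V$ and all such $w$ are $O(|x|^{-1-\alpha})$. So this is the usual notion of nondegeneracy in $L^2$.

**Proposition 5.** *There is $\eta_0=\eta_0(s)>0$ with the following property. Let $g$ be a smooth admissible function with nondegenerate pulses $V_\pm$ whose masses satisfy $0<|M_-|<\eta_0|M_+|$. Let $\sigma>0$, and let $\ell$ be sufficiently large. Then for every $e\in\{0,1\}^{\mathbb Z}$ there is a solution $u$ with*

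$$\Big\|u-\sum_kV_+(\cdot-\ell X_k)-\sum_ke_kV_-(\cdot-\ell Y_k)\Big\|_\infty\le\sigma .$$

*Here $X_0=0$, $|X_{k+1}-X_k-1|\le\frac14$, and $Y_k$ lies in the closed middle third of $[X_k,X_{k+1}]$. If $e$ is periodic, so is $u$.*

*Proof.* It suffices to treat periodic $e$, with a threshold for $\ell$ independent of $e$. The general case then follows by periodic approximation of $e$ and Arzelà–Ascoli.

**Step 1: reduction.** Consider points $x_i$ with $\ell/4\le x_{i+1}-x_i\le2\ell$, carrying pulses $V_i\in\{V_+,V_-\}$ of mass $M_i$. Assume $x_{i+n}=x_i+\Lambda$ and $V_{i+n}=V_i$. All constants, and all $o(1)$ terms as $\ell\to\infty$, will be uniform over these configurations and over $n$.

Fix $Z\in C_c^\infty(\mathbb R)$ with $\int ZV_\pm'\ne0$. Set $Z_i=Z(\cdot-x_i)$ and $W=\sum_iV_i(\cdot-x_i)$. We seek a continuous $\Lambda$-periodic $u=W+\phi$ and $n$-periodic numbers $\lambda_i$ such that

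$$u=G*\rho,\qquad\rho=g(u)+\sum_i\lambda_iZ_i,\qquad\int\phi Z_i=0\ \text{ for all }i. \tag{16}$$

The linear operator

$$\mathcal N(\phi,\lambda)=\Big(\phi-G*\big(g'(W)\phi+\textstyle\sum_i\lambda_iZ_i\big),\ \big(\int\phi Z_i\big)_i\Big)$$

is a compact perturbation of the identity. We claim that $\|\mathcal N^{-1}\|\le C$ in the supremum norms when $\ell$ is large.

Otherwise there is a sequence with $\ell\to\infty$, $\max(\|\phi\|_\infty,\|\lambda\|_\infty)=1$ and $\mathcal N(\phi,\lambda)\to0$. Choose a point $y$ with $|\phi(y)|=1$, or else $y=x_i$ with $|\lambda_i|=1$. If $\operatorname{dist}(y,\{x_i\})\to\infty$, the equation gives $\phi(y)\to0$, which is impossible. In the other case, translate the nearest $x_i$ to the origin. Since $\phi$ is within $o(1)$ of an equicontinuous family, a subsequence converges locally to a nonzero pair $(\phi_*,\lambda_*)$ with

$$\phi_*=G*(g'(V)\phi_*+\lambda_*Z),\qquad\int\phi_*Z=0,\qquad V\in\{V_+,V_-\}.$$

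Pairing with $g'(V)V'$ gives $\lambda_*\int ZV'=0$. Hence $\lambda_*=0$. Nondegeneracy and the constraint then give $\phi_*=0$. This contradiction proves the claim.

System (16) is equivalent to

$$\mathcal N(\phi,\lambda)=\Big(G*\big[g(W)-\textstyle\sum_ig(V_i(\cdot-x_i))\big]+G*\big[g(W+\phi)-g(W)-g'(W)\phi\big],\ 0\Big).$$

The first bracket is $O(\ell^{-1-\alpha})$. The contraction principle gives a unique solution in a fixed small ball, and its norm is $o(1)$. By uniqueness and Arzelà–Ascoli, $u$ and $\rho$ depend continuously on the $x_i$, in the topology of locally uniform convergence.

Put $z_i=(x_i+x_{i+1})/2$ and $J_i=(z_{i-1},z_i)$. Outside a fixed neighbourhood of the $x_i$ we have $|\rho|\le\frac12|u|$. So (15) gives

$$|u(x)|+|\rho(x)|\le C(1+|x-x_i|)^{-1-\alpha}\quad\text{on }J_i. \tag{17}$$

**Step 2: the flux.** Define

$$H(z)=\iint_{x<z<y}|G'(y-x)|\,\rho(x)\rho(y)\,dx\,dy-\int_0^{u(z)}g(t)\,dt .$$

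The derivative of the double integral is $\rho\,(G*\rho)'$. This is a direct computation when $G$ is replaced by $e^{-t|x|}$, and it follows for $G$ by integrating in $t$ as in (14). Hence $H'=(\rho-g(u))u'$, and

$$H(z_i)-H(z_{i-1})=\lambda_i\int Z_iu'=\lambda_i\Big(\int ZV_i'+o(1)\Big).$$

The last equality follows by integrating by parts. Therefore, **if $H(z_i)$ is independent of $i$, then all $\lambda_i$ vanish and $u$ is a solution.**

**Step 3: asymptotics.** We claim that

$$\kappa^{-1}H(z_k)=\sum_{i\le k<j}M_iM_j(x_j-x_i)^{-\beta}+o(\ell^{-\beta}). \tag{18}$$

If $x<z_k<y$ and $y-x\le\ell/16$, both points are at distance at least $\ell/16$ from every $x_i$. By (17), these pairs contribute $O(\ell^{-2-2\alpha})=o(\ell^{-\beta})$. The same bound holds for $\int_0^{u(z_k)}g$.

For the other pairs $(x,y)\in J_i\times J_j$ we have $|G'(y-x)|\le C((j-i)\ell)^{-\beta}$. Note that $\sum_{i\le k<j}(j-i)^{-\beta}=\zeta(\beta-1)<\infty$. Let $K_i=[x_i-\sqrt\ell,x_i+\sqrt\ell]$. By (17) and Step 1,

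$$\int_{J_i}|\rho|\le C,\qquad\int_{J_i\setminus K_i}|\rho|=o(1),\qquad\int_{K_i}\rho=M_i+o(1).$$

On $K_i\times K_j$ we have $|G'(y-x)|=(\kappa+o(1))(x_j-x_i)^{-\beta}$. Summing proves (18).

**Step 4: choosing the positions.** Let $\eta=M_-/M_+$. Take sequences $\xi_k\in[-\delta,\delta]$ and $t_k\in[\frac13,\frac23]$ with the same period as $e$, where $\delta\le\frac14$. Put

$$X_0=0,\qquad X_{k+1}=X_k+1+\xi_k,\qquad Y_k=X_k+t_k(1+\xi_k).$$

Place $V_+$ at each $\ell X_k$, and place $V_-$ at $\ell Y_k$ when $e_k=1$.

Let $h_k$ be the value of $\ell^\beta H/(\kappa M_+^2)$ at the midpoint following $\ell X_k$. When $e_k=1$, let $h_k'$ be its value at the midpoint following $\ell Y_k$. In this step, $O(\cdot)$ constants depend only on $s$. By (18) and Taylor's formula,

$$h_k=\zeta(\beta-1)-(\mathcal M\xi)_k+O(\delta^2+|\eta|)+o(1),$$

where

$$(\mathcal M\xi)_k=\beta\sum_{r\ge1}r^{-\beta-1}\sum_{l\in\mathbb Z}(r-|l-k|)_+\,\xi_l .$$

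The operator $\mathcal M$ is convolution with an $\ell^1$ kernel. Its symbol is a positive combination of Fejér kernels, and the term $r=1$ shows that it is at least $\beta$. By Wiener's lemma, $\mathcal M^{-1}$ is a bounded convolution operator on $\ell^\infty(\mathbb Z)$.

When $e_k=1$, (18) also gives

$$F_k:=\frac{h_k'-h_k}{\eta}=\Psi(t_k)+O(\delta+|\eta|)+o(1),\qquad\Psi(t)=\sum_{j\ge0}\big[(j+1-t)^{-\beta}-(j+t)^{-\beta}\big].$$

Note that $\Psi(\frac13)<0<\Psi(\frac23)$. When $e_k=0$, set $F_k=0$.

Choose $\delta$ small, then $\eta_0$ small, both depending only on $s$. For large $\ell$ we then have:

* $\|\xi+\mathcal M^{-1}(h-\zeta(\beta-1))\|_\infty\le\delta$;
* if $e_k=1$, then $F_k<0$ when $t_k=\frac13$, and $F_k>0$ when $t_k=\frac23$.

Apply Brouwer's theorem to the map that sends $\xi$ to $\xi+\mathcal M^{-1}(h-\zeta(\beta-1))$ and sends $t_k$ to the point of $[\frac13,\frac23]$ nearest to $t_k-F_k$. At a fixed point, $h_k=\zeta(\beta-1)$ and $F_k=0$ for all $k$. All the fluxes are then equal, and Step 2 completes the proof. ∎

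## 8. Proof of Theorem B

**Lemma 6.** *Let $V$ be a nondegenerate pulse for an admissible $g$, and let admissible $g_j$ converge to $g$ in $C^1_{\rm loc}$. Then for large $j$, $g_j$ has a nondegenerate pulse $V_j$, and $V_j\to V$ uniformly and in $L^1$.*

*Proof.* The map $w\mapsto w-G*(g'(V)w)$ is a compact perturbation of the identity on $C_0(\mathbb R)$. It is injective on even functions, so the implicit function theorem gives $V_j$. The kernel of the linearization at $V_j$ contains $V_j'$, and it has dimension at most one by upper semicontinuity. The bound (15) holds uniformly in $j$, which gives convergence in $L^1$. ∎

We use two results of Frank and Lenzmann [FL].

* **(FL1)** If $p>1$, with $p<\frac{1+2s}{1-2s}$ when $s<\frac12$, then $AV+V=V^p$ has a positive nondegenerate pulse.
* **(FL2)** Suppose that the second eigenvalue of $A$ plus a bounded potential lies below the essential spectrum. Then an even continuous eigenfunction for it changes sign exactly once on $(0,\infty)$.

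### A polynomial for every $s$

Take $p$ and $V$ from (FL1), and fix $0<\eta<\eta_0$. The admissible function

$$g(u)=(u^+)^p-\eta^{1-p}(u^-)^p$$

has the nondegenerate pulses $V$ and $-\eta V$. Approximate $g$ in $C^1_{\rm loc}$ by admissible polynomials. By Lemma 6, a sufficiently close approximation satisfies the hypotheses of Proposition 5.

### The cubic for $s\ge1/2$

Let $g(u)=-u^2+\tau u^3$. By (FL1) with $p=2$ and Lemma 6, for small $\tau$ there is a nondegenerate pulse $V_-$. As $\tau\to0$, it converges to $-V$ and its mass converges to $-\int V$.

It remains to find a positive nondegenerate pulse whose mass tends to infinity. We take $V_+(x)=\tau^{-1}v(\tau^{-1/\alpha}x)$, where

$$Av=F(v):=v^3-v^2-\tau v .$$

Its mass is $M_+=\tau^{1/\alpha-1}\int v$.

*Existence.* Write $[v]^2=\langle Av,v\rangle$ and $\mathcal E(v)=[v]^2+\tau\|v\|_2^2$. Consider

$$J(v)=\tfrac12\mathcal E(v)+\tfrac13\|v\|_3^3-\tfrac14\|v\|_4^4 .$$

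On each open ray in $H^s(\mathbb R)$, $J$ has a unique critical point, which is a nondegenerate maximum. These points form the Nehari manifold. On it,

$$\mathcal E(v)+\|v\|_3^3=\|v\|_4^4,\qquad J(v)=\tfrac14\mathcal E(v)+\tfrac1{12}\|v\|_3^3. \tag{19}$$

By rearrangement, $J$ has a symmetric decreasing minimizing sequence $v_j$ on this manifold. It is bounded in $H^s$, so a subsequence converges weakly in $H^s$ and strongly in $L^3\cap L^4$. The limit $v$ is nonzero by (19) and Sobolev's inequality. Since $J(tv)\le\liminf J(v_j)$ for all $t>0$, a multiple of $v$ is a minimizer.

This gives a symmetric decreasing solution $v\ge0$ in $H^\alpha\subset C_0$. By minimality, $L=A-F'(v)$ has exactly one negative eigenvalue.

*Nondegeneracy.* The resolvent kernels of $A$ are strictly decreasing in $|x|$, so they improve positivity on odd functions restricted to $x>0$. By the Perron–Frobenius theorem, $v'<0$ on $(0,\infty)$ and $v'$ spans the odd kernel of $L$.

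Suppose $w\ne0$ is even and $Lw=0$. By (FL2), $w$ changes sign exactly once on $(0,\infty)$, say at $x_0$. Since $w\in L^1$, integrating its equation gives $\int F'(v)w=0$. Pairing the equation with $v(tx)$ gives

$$\int F'(v)\,w\,v(tx)\,dx=t^\alpha\int F(v(tx))\,w\,dx .$$

Evaluate this identity and its $t$-derivative at $t=1$. Differentiation is allowed because $xv'$ is bounded, by (15). We find that $w$ is also orthogonal to $vF'(v)-F(v)$ and to $F(v)$. Hence $w$ is orthogonal to

$$\chi_1=vF'-3F=v^2+2\tau v\qquad\text{and}\qquad\chi_2=3\chi_1-F'=(2+6\tau)v+\tau .$$

The ratio $\chi_1/\chi_2$ is strictly increasing in $v\ge0$. So some combination $\chi_1-c\chi_2$ is positive on $(0,x_0)$ and negative on $(x_0,\infty)$. This contradicts orthogonality.

*Mass.* For $\tau\le1$ the minimum of $J$ is bounded, so $E=[v]^2+\|v\|_3^3\le C$ by (19). Since $s\ge\frac12$, splitting into low and high frequencies gives

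$$\|v\|_q\le C_q([v]+\|v\|_3),\qquad3\le q<\infty .$$

Thus $\|v\|_5\le C$ and $E\le\|v\|_4^4\le C(E^2+E^{4/3})$. It follows that $\|v\|_4\ge c>0$, and then $\int v\ge c'>0$ by Hölder's inequality. If $\alpha>1$, this proves $M_+\to\infty$.

Let $\alpha=1$, and suppose that $\int v$ stays bounded along a sequence $\tau\to0$. Then $v\le C\min(|x|^{-1},|x|^{-1/5})$. By Helly's theorem, a subsequence converges in $L^2\cap L^4$ to a nonzero symmetric decreasing $v_0\in L^1$, with

$$Av_0=h:=v_0^3-v_0^2\in L^1 .$$

The identity $|\xi|\hat v_0=\hat h$ gives $\int h=0$. Monotonicity and integrability give $v_0=o(1/|x|)$, so $h=o(x^{-2})$ at infinity. Consequently

$$|\xi|\hat v_0(\xi)=\int h(x)(\cos\xi x-1)\,dx=o(|\xi|)\qquad(\xi\to0).$$

Thus $\int v_0=0$, a contradiction. So $M_+\to\infty$ in this case too, and Proposition 5 applies for all small $\tau$.

### Reading the sequence from the solution

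In both constructions there is $a>0$ such that

$$V_+(0)>2a,\qquad V_+>-a/2,\qquad V_-(0)<-2a,\qquad V_-<a/2 .$$

Put $f(u)=g(u)-u$. Let $u_e$ be given by Proposition 5 with $\sigma=a/4$ and $\ell$ large.

The set $\{u_e>a\}$ contains every $\ell X_k$ and lies within a distance $R$ of these points, where $R$ is independent of $\ell$. The set $\{u_e<-a\}$ contains the points $\ell Y_k$ with $e_k=1$ and lies within distance $R$ of them. Midway between consecutive pulses, $|u_e|<a/2$.

For $\ell\gg R$, the set $\{u_e>a\}$ therefore splits into well-separated clusters, one for each $k$. Moreover, $e_k=1$ exactly when $u_e$ drops below $-a$ between clusters $k$ and $k+1$. This rule commutes with translations and reflections, which proves (ii). It also shows that $e$ is periodic whenever $u_e$ is, and that $u_e$ has no limit at $\pm\infty$. Proposition 5 gives the remaining implication in (i). ∎

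## 9. What is not proved

Theorem A does not exclude components of $\mathfrak S$ that are disconnected from the constant solutions and consist of solutions with several lobes per minimal period. Theorem B shows that excluding them would require special properties of the quadratic nonlinearity. Uniqueness for $s<1/2$ and orbital stability along the whole branch are not addressed here.
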